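\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calw}{\mathcal{W}}

\title[Cyclic factorizations and finite maximal codes]{Every factorization of a cyclic group comes from a finite maximal code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite maximal code over the alphabet $\{a,b\}$ contains exactly one power $a^n$ of the letter $a$. The ways in which its words enter and leave long runs of that letter give rise to factorizations $P\oplus Q=\mathbb{Z}_n$. Lam proved in 1997 that all Haj\'os factorizations arise in this way. These are the factorizations that can be taken apart by repeatedly removing a period.

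We prove that every factorization arises. If $P\oplus Q=\mathbb{Z}_n$, then for a suitable word $\omega$ the set $\{a^n\}\cup a^P\omega a^Q$ is contained in a finite maximal code. Moreover, any finite collection of mutually complementary factors can be realized in a single code. The proof includes a saturating set argument in the style of {\L}aba and Londner, and uses Prajapati's stripe collapse as a substitute for periodicity. As applications, we obtain a criterion for finite completion, and we find all orders $n$ for which a finite maximal code can fail to have a Krasner border.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

A set $M$ of nonempty words over the alphabet $\Sigma=\{a,b\}$ is a {\em code} if no word is a product of elements of $M$ in two different ways. A code is {\em maximal} if no other code over $\Sigma$ contains it. Every code lies in a maximal one, but Restivo \cite{Res} found finite codes that lie in no finite maximal code. Those that do are said to have a {\em finite completion}. We refer to \cite{BPR} for the general theory.

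One of the main sources of information about finite maximal codes is their connection with tilings of cyclic groups. Let $P,Q$ be finite subsets of $\NN=\{0,1,2,\dots\}$. We write $P\oplus Q=\ZZ_n$, and call this a {\em factorization}, if each residue modulo $n$ is equal to $i+j$ for exactly one pair $(i,j)\in P\times Q$. Now let $M$ be a finite maximal code, and let $a^n$ be the power of $a$ that it contains. For a word $\omega$, Perrin and Sch\"utzenberger \cite{PS} considered the set
$$
C_M(\omega)=\{(i\bmod n,\ j\bmod n):\ a^i\omega a^j\in M^*\}\subset\ZZ_n\times\ZZ_n,
$$
where $M^*$ denotes the set of products of words from $M$. They proved that it always has $n$ elements (see \cite[Proposition 12.2.4]{BPR}). If $C_M(\omega)$ is a rectangle $P\times Q$, then $P\oplus Q=\ZZ_n$, and we will say that this factorization {\em occurs} in $M$. Restivo, Salemi and Sportelli \cite{RSS} associated a factorization with each finite maximal code containing the word $b$, and used it to show that certain codes have no finite completion. The connection was developed further in \cite{ZS}, \cite{DF}, \cite{Cor}.

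This article is concerned with the inverse problem: which factorizations occur in finite maximal codes? To state the known result, we need a definition. A factorization of $\ZZ_n$ is of {\em Haj\'os type} if $n=1$, or if one factor is periodic modulo $n$ and the factorization of the corresponding quotient group is again of Haj\'os type. We write $a^P=\{a^i:\ i\in P\}$.

\begin{theorem}\label{thm-lam} \cite{Lam}
Let $P,Q\subset\{0,1,\dots,n-1\}$, and suppose that $P\oplus Q=\ZZ_n$ is of Haj\'os type. Then $\{a^n\}\cup a^Pba^Q$ has a finite completion.
\end{theorem}

Cordero \cite{Cor} extended this to a Haj\'os-type subclass of the {\em complete bayonet codes}. These are the $n$-element sets $X\subset\{0,\dots,n-1\}^2$ for which $\{a^n\}\cup\{a^iba^j:(i,j)\in X\}$ is a code. He also asked whether every complete bayonet code is of the form $C_M(\omega)$. His completions are compositions of prefix and suffix codes, obtained by induction along the periods.

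Such an induction cannot begin if neither factor is periodic. Factorizations of this kind go back to Haj\'os and de Bruijn \cite{deB}, and the smallest have $n=72$. To our knowledge, no published construction of a finite maximal code produces one. There was also reason to expect that none could, since Sch\"utzenberger's factorization conjecture would allow only factorizations of Haj\'os type to occur (see \cite{DF}, \cite{Cor}). Our main result is that there is no restriction at all.

\begin{theorem}\label{thm-main}
Let $P\oplus Q=\ZZ_n$ be any factorization. Then there are a word $\omega\in b\Sigma^*b$ and a finite maximal code $M$ such that
$$
\{a^n\}\cup a^P\omega a^Q\subset M.
$$
In particular, $C_M(\omega)=P\times Q$ modulo $n$.
\end{theorem}

Two factorizations that occur in the same code must be able to exchange their factors (Remark \ref{rem-necessary}). The next theorem shows that this is the only constraint. It also covers many complete bayonet codes that are not rectangles.

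\begin{theorem}\label{thm-families}
Let $\calp,\calq$ be finite nonempty families of finite subsets of $\NN$ such that $P\oplus Q=\ZZ_n$ for all $P\in\calp$ and $Q\in\calq$. Then there is a finite maximal code $M$, containing $a^n$, with the following property. For every $P\in\calp$ and every choice of sets $Q_i\in\calq$, $i\in P$, there is a word $\omega\in b\Sigma^*b$ such that
$$
a^i\omega a^j\in M\quad\hbox{for all }i\in P,\ j\in Q_i.
$$
\end{theorem}

We give two applications. The first shows that the known necessary condition for finite completion is also sufficient, once the middle word is allowed to vary.

\begin{corollary}\label{cor-criterion}
Let $P,Q\subset\NN$ be finite and nonempty. The following are equivalent:

(i) for some $\omega\in b\Sigma^*b$, the set $\{a^n\}\cup a^P\omega a^Q$ has a finite completion;

(ii) there is a factorization $P'\oplus Q'=\ZZ_n$ with $P\subset P'$ and $Q\subset Q'$.
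\end{corollary}

For the second, call $(I,J)$ a {\em Krasner pair} if the sums $i+j$, with $i\in I$ and $j\in J$, run through $0,1,\dots,n-1$ once each. Such a pair is a {\em Krasner border} of $X\subset\ZZ_n^2$ if $X\oplus(J\times I)=\ZZ_n^2$. Cordero \cite{Cor} proved that every complete bayonet code, and hence every set $C_M(\omega)$, has a Krasner border if $n$ is a product of at most three primes or has the form $p^kq$ with $p,q$ prime. He showed that this fails for abstract bayonet codes of all other orders. We prove that it also fails inside finite maximal codes.

\begin{corollary}\label{cor-orders}
There exist a finite maximal code $M$ containing $a^n$ and a word $\omega$ such that $C_M(\omega)$ has no Krasner border if and only if $n$ is a product of two coprime composite numbers.
\end{corollary}

Our results have two limitations. The word $\omega$ in Theorem \ref{thm-main} is long, whereas in Theorem \ref{thm-lam} it is a single letter. In addition, we answer Cordero's question only for the complete bayonet codes described in Theorem \ref{thm-families}. We return to both points in Section \ref{sec-questions}.

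Our approach has points of contact with the work of {\L}aba and Londner \cite{LL} on integer tilings. They deal with tilings that have no subgroup structure in two steps. They first use divisor exclusion to locate the {\em saturating sets}, that is, the parts of the tiles that contribute to a given count. They then {\em shift fibers}, exchanging one part of a tile for another that covers the same points. We use an argument of the first kind in Lemma \ref{lem-split}, and Lemma \ref{lem-shift} resembles the second step, with a code in the role of the tile.

Section \ref{sec-prelim} introduces codes {\em adapted} to two complementary families of subsets of $\ZZ_n$. The defining condition is that a certain number of parses always equals 1, and it serves us much as the box product identity serves \cite{LL}. It is a version, for families, of the borders of \cite{Cor} and the companion factorizations of \cite{ZS}, \cite{DF}.

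In Section \ref{sec-lines}, we study the saturating sets of lines in $\ZZ_n$. Divisor exclusion confines one of them to a residue class modulo a prime. This is a form of the splitting used in \cite{LL2}. The fact that the same factor is confined on every line is due to Prajapati \cite{Pra}, and it is the main step in his recent proof of the Coven--Meyerowitz conjecture \cite{CM}. We include a short proof based on his argument.

Section \ref{sec-reduction} contains the main construction. It lifts an adapted code of order $n/p$ to one of order $n$, without assuming any periodicity. The tool is the classical composition of codes. The new ingredient is the choice of the inner code: its word lengths are all congruent modulo the part of $n$ prime to $p$, and the outer code is allowed to react only to words at which all inner parses merge.

The resulting code is compatible with the given factorization but need not contain it. In Section \ref{sec-shifting}, we prove a fiber shifting lemma for codes, which lets us insert prescribed factors on either side. The proofs are completed in Section \ref{sec-proofs}.


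\section{Notation and preliminaries}\label{sec-prelim}

\subsection{Words and parses}

We write $\Sigma^*$ for the set of finite words, $a^*$ for the set of powers of $a$, and $|w|$ for the length of $w$. We will use the following classical theorem of Sch\"utzenberger.

\begin{theorem}\label{thm-complete} \cite[Section 2.5]{BPR}
A finite code $M$ is maximal if and only if every word is a factor of some word in $M^*$. In that case, $M$ contains a power of each letter.
\end{theorem}

\begin{definition}\label{def-parse} {\bf (Configurations and parses)}
A {\em configuration} is a two-sided infinite word with finitely many letters $b$. Its letters occupy the intervals $[t,t+1]$, $t\in\ZZ$. For $w\in\Sigma^*$, we write $\langle w\rangle$ for the configuration that has $w$ on $[0,|w|]$ and the letter $a$ elsewhere.

Let $M$ be a finite set of nonempty words. An {\em $M$-parse} of a configuration is a set of integers, unbounded in both directions, such that the word between any two consecutive elements belongs to $M$. The elements of a parse are its {\em cuts}.
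\end{definition}

Suppose that $M\cap a^*=\{a^n\}$, and that the words of $M$ have length at most $\ell$. If all letters $b$ of a configuration lie in $[s,t]$, then every $M$-parse coincides with a single residue class modulo $n$ on $(-\infty,s-\ell]$. We call this its {\em left class}. In the same way, it coincides with its {\em right class} on $[t+\ell,\infty)$.

\subsection{Divisor exclusion}

We need two facts about a factorization $A\oplus B=\ZZ_n$.

\begin{theorem}\label{thm-sands} {\bf (Divisor exclusion; Sands \cite{Sands})}
If $x,x'\in A$ and $y,y'\in B$ satisfy $(x-x',n)=(y-y',n)$, then $x=x'$ and $y=y'$.
\end{theorem}

\begin{lemma}\label{lem-owner} {\rm (\cite[Lemma 2.1]{CM}; see also \cite[Section 2.4]{LL})}
For each prime $p\mid n$, exactly one of $A$ and $B$ is equidistributed modulo $p$.
\end{lemma}

\subsection{Dual families and adapted codes}

\begin{definition}\label{def-dual} {\bf (Dual families)}
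Two nonempty, translation-invariant families $\calu,\calw$ of subsets of $\ZZ_n$ are {\em dual} if
$$
|U\cap W|=1\quad\hbox{for all }U\in\calu,\ W\in\calw.
$$
The pair $(\calu,\calw)$ is {\em closed} if every set that meets each member of one family exactly once belongs to the other family.
\end{definition}

By translation invariance, duality means that $(-U)\oplus W=\ZZ_n$ for all $U$ and $W$. Also, every element of $\ZZ_n$ lies in some member of each family.

Any dual pair can be enlarged to a closed one. First replace $\calw$ by the family of all sets that meet each member of $\calu$ once. Then replace $\calu$ by the family of all sets that meet each member of the new $\calw$ once.

\begin{definition}\label{def-adapted} {\bf (Adapted codes)}
Let $M$ be a finite set of nonempty words with $M\cap a^*=\{a^n\}$. We say that $M$ is {\em adapted} to $(\calu,\calw)$ if, for all $U\in\calu$ and $W\in\calw$, every configuration has exactly one $M$-parse with left class in $U$ and right class in $W$.

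A word $\omega$ containing $b$ is {\em rectangular} for $M$ if the pairs (left class, right class) of the $M$-parses of $\langle\omega\rangle$ form a product set.
\end{definition}

\begin{lemma}\label{lem-adapted}
If $M$ is adapted to a dual pair, then it is a finite maximal code, and a parse of a configuration is determined by its two classes.
\end{lemma}

\begin{proof}
The last statement follows by choosing $U$ and $W$ that contain the given classes. If a word $w$ had two factorizations over $M$, we could extend both by copies of $a^n$ and obtain two parses of $\langle w\rangle$ with the same classes. Hence $M$ is a code. Since every $\langle w\rangle$ has a parse, Theorem \ref{thm-complete} shows that $M$ is maximal.
\end{proof}

Reversing all words takes a code adapted to $(\calu,\calw)$ to one adapted to the {\em reversed pair} $(-\calw,-\calu)$. Reversal preserves closed pairs and rectangular words.


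\section{Saturating sets of lines}\label{sec-lines}

Throughout this section, $p$ is a prime and $n=p^eR$, with $e\geq1$ and $p\nmid R$. For $A\subset\ZZ_n$ and $r\in\ZZ_p$, let $A_r=\{x\in A:\ x\equiv r\bmod p\}$. A {\em line} is a coset of $R\ZZ_n$. Each line has $p^{e-1}$ points in each residue class modulo $p$.

\subsection{Splitting}

Let $A\oplus B=\ZZ_n$. The {\em saturating sets} of a line $\Lambda$ are
$$
A_\Lambda=\{x\in A:\ (x+B)\cap\Lambda\neq\emptyset\},\qquad
B_\Lambda=\{y\in B:\ (y+A)\cap\Lambda\neq\emptyset\}.
$$

\begin{lemma}\label{lem-split}
For each line $\Lambda$, exactly one of $A_\Lambda$ and $B_\Lambda$ is contained in a single residue class modulo $p$.
\end{lemma}

\begin{proof}
Let $x,x'\in A$ and $y,y'\in B$, with $x+y$ and $x'+y'$ in $\Lambda$. Then $(x-x',R)=(y-y',R)$. If $p$ divided neither difference, we would have $(x-x',n)=(y-y',n)\neq n$, contrary to Theorem \ref{thm-sands}.

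It follows that any two of the pairs $(x\bmod p,\ y\bmod p)$ with $x+y\in\Lambda$ agree in some coordinate. A set of pairs with this property is constant in one of the coordinates. It cannot be constant in both, because $\Lambda$ meets every residue class modulo $p$.
\end{proof}

The next result is contained in \cite[Sections 3--4]{Pra}, and the argument modulo $p$ below is taken from there.

\begin{proposition}\label{prop-collapse} {\bf (Stripe collapse; Prajapati \cite{Pra})}
If $B$ is equidistributed modulo $p$, then each set $A_r+B$ is a union of lines.
\end{proposition}

\begin{proof}
We work in $\ZZ[X]/(X^R-1)$, and represent the line $h+R\ZZ_n$ by $X^h$. Let
$$
\alpha_i=\sum_{x\in A_i}X^x,\quad \beta_j=\sum_{y\in B_j}X^y,\quad
\alpha=\sum_i\alpha_i,\quad \beta=\sum_j\beta_j,\quad J=\sum_{h=0}^{R-1}X^h.
$$
Let $E_i$ be the sum of the lines with $A_\Lambda\subset A_i$, and let $G_j$ be the sum of those with $B_\Lambda\subset B_j$. Put $E=\sum_iE_i$ and $G=\sum_jG_j$. By Lemma \ref{lem-split}, $E+G=J$.

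A line counted by $E_i$ has exactly $p^{e-1}$ points in $A_i+B_j$ for each $j$, namely its points in the class $i+j$ modulo $p$. It has none in $A_{i'}+B_j$ for $i'\neq i$. The lines counted by $G_j$ behave symmetrically. Therefore
\begin{equation}\label{e-stripes}
\alpha_i\beta_j=p^{e-1}(E_i+G_j).
\end{equation}
Substitute this into $(\alpha_0\beta)(\alpha\beta_0)=(\alpha\beta)(\alpha_0\beta_0)$, use that $\alpha\beta=p^eJ$, and divide by $p^{2e-2}$. We get
$$
(pE_0+G)(E+pG_0)=pJ(E_0+G_0).
$$
Hence $EG\equiv0$ modulo $p$. Since $G=J-E$ and $EJ=E(1)J$, it follows that $E^2\equiv E(1)J$. Consequently,
$$
E(X^p)\equiv E(X)^p\equiv E(1)^{p-1}J\pmod p.
$$
As $p\nmid R$, the coefficients of $E(X^p)$ are a permutation of those of $E$. They are equal to 0 or 1, so that $E=0$ or $E=J$.

Suppose that $E=0$. Then (\ref{e-stripes}) at $X=1$ shows that $|A_i|\,|B_j|$ does not depend on $i$. Thus $A$ is equidistributed modulo $p$, contrary to Lemma \ref{lem-owner}. We conclude that $E=J$, so that each line is contained in one of the disjoint sets $A_r+B$.
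\end{proof}

\subsection{Reduced families}

Let $(\calu,\calw)$ be a dual pair. By Lemma \ref{lem-owner}, either all members of $\calw$ are equidistributed modulo $p$, or all members of $\calu$ are. Passing to the reversed pair exchanges the two cases. We assume for the rest of this section that the first case holds.

The quantity $|(U_r+\delta)\cap W|$ is the indicator function of $(-U_r)+W$ evaluated at $\delta$. Proposition \ref{prop-collapse}, applied with $A=-U$ and $B=W$, therefore gives
\begin{equation}\label{e-invariance}
|(U_r+\delta)\cap W|=|(U_r+\delta')\cap W|\quad\hbox{whenever }\delta\equiv\delta'\bmod R.
\end{equation}

Let $n'=n/p$. For $S\subset\ZZ_n$ and $c\in\ZZ$, define
$$
S^{(c)}=\{g\in\ZZ_{n'}:\ pg+c\in S\}.
$$
We call the integers $c_0,\dots,c_{p-1}$ {\em admissible} if they are all congruent modulo $R$ and $c_r\equiv r\bmod p$ for each $r$.

\begin{lemma}\label{lem-reduced}
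Let $\calu'$ consist of the sets $\bigcup_rU^{(c_r)}$, where $U\in\calu$ and $c_0,\dots,c_{p-1}$ are admissible. Let $\calw'$ consist of the sets $W^{(c)}$, where $W\in\calw$ and $c\in\ZZ$. Then these unions are disjoint, and $\calu',\calw'$ are dual families in $\ZZ_{n'}$.
\end{lemma}

\begin{proof}
Both families are translation-invariant. The map $g\mapsto pg+c_r$ is a bijection from $\ZZ_{n'}$ onto the class $r$ modulo $p$ in $\ZZ_n$. Using (\ref{e-invariance}), we get
$$
\sum_r|U^{(c_r)}\cap W^{(c)}|=\sum_r|(U_r+c-c_r)\cap W|=|(U+c-c_0)\cap W|=1.
$$
In particular, the members of $\calw'$ are nonempty, so that every point of $\ZZ_{n'}$ lies in one of them. The same identity then shows that the sets $U^{(c_r)}$ are disjoint and that the families are dual.
\end{proof}


\section{A reduction for codes}\label{sec-reduction}

Our goal in this section is the following.

\begin{proposition}\label{prop-rectangle}
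For every dual pair in $\ZZ_n$, there is an adapted code that has a rectangular word.
\end{proposition}

The proof is by induction on $n$. A code adapted to the reduced families will be read over a new alphabet $V$, whose elements are words in $a$ and $b$. A configuration will have $p$ different $V$-parses, and we must keep them consistent with one another. For as long as they stay apart, they will drift only by multiples of $R$, which is harmless by (\ref{e-invariance}). The outer code will see the letter $b$ only at places where they have merged.

\subsection{The inner code}

\begin{lemma}\label{lem-inner}
Let $p$ be a prime with $p\nmid R$. There is a finite code $V$, and a nonempty subset of $V$ whose elements we call {\em marked}, with the following properties.

(i) $V\cap a^*=\{a^p\}$, the word $a^p$ is not marked, and $|v|\equiv p\bmod R$ for all $v\in V$.

(ii) For each $r\in\ZZ_p$, every configuration has exactly one $V$-parse $\pi_r$ with left class $r$.

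(iii) If one of the parses $\pi_r$ of a configuration has a marked word ending at $t$, then all of them do, and they all agree on $[t,\infty)$.
\end{lemma}

\begin{proof}
For $0\leq i<p$, choose a positive multiple $e_i$ of $p$ such that $i+e_i\equiv p\bmod R$. Define
$$
Z=\{a^p\}\cup\bigcup_{i=0}^{p-1}a^ib\,\Sigma^{e_i-1}.
$$
All words of $Z$ have length $p$ modulo $R$. Every right-infinite word has exactly one prefix in $Z$. Hence $Z$ is a code, a cut of a $Z$-parse determines all later cuts, and each configuration has exactly one $Z$-parse with a given left class modulo $p$.

Let $\lambda$ be the maximal length of a word in $Z$, let $E=\max_ie_i$, and put
$$
\sigma=a^\lambda\,b\,a^{E-1}\,b^{e_0}.
$$
We claim that, wherever $\sigma$ appears in a configuration, its final block $b^{e_0}$ is one of the words of every $Z$-parse. Place the first $b$ of $\sigma$ on $[0,1]$. The parse has a cut in $[-\lambda,0]$. It continues with copies of $a^p$ until it reaches a cut $-i$ with $0\leq i<p$. The next cut is $e_i$. Since $E-e_i$ is a nonnegative multiple of $p$, further copies of $a^p$ lead to the cut $E$. The word starting there is $b^{e_0}$, as claimed.

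Now choose $k\geq|\sigma|$ with $k\equiv1\bmod R$, and define
$$
V=\{a^p\}\cup Z^{k-1}(Z\setminus\{a^p\}).
$$
Mark the words of $V$ that end with $\sigma$. There is at least one: in a $Z$-parse of $\langle\sigma\rangle$, take the last $k$ words up to the end of $\sigma$. Property (i) is immediate.

Every $V$-parse refines uniquely to a $Z$-parse. Conversely, every $Z$-parse contains exactly one $V$-parse, which is found from right to left. Far to the right, all $Z$-words equal $a^p$, and all $Z$-cuts must be $V$-cuts. From a $V$-cut, we must step back over one $Z$-word if that word is $a^p$, and over $k$ of them otherwise. This proves (ii). It follows, as in Lemma \ref{lem-adapted}, that $V$ is a code.

Finally, suppose that some $\pi_r$ has a marked word ending at $t$. By the claim, every $Z$-parse has the word $b^{e_0}$ ending at $t$, and so all $Z$-parses agree on $[t,\infty)$. The right-to-left rule then produces the same $V$-cuts in all of them, down to and including $t$. In each parse, the $V$-word ending at $t$ consists of $k$ words of $Z$. Its length is at least $|\sigma|$, so that it ends with $\sigma$. This proves (iii).
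\end{proof}

\subsection{Proof of Proposition \ref{prop-rectangle}}

If $n=1$, take $M=\{a,b\}$ and the word $b$. Suppose that $n>1$, choose a prime $p\mid n$, and use the notation of Section \ref{sec-lines}. Since we may reverse the code at the end, we can assume that the members of $\calw$ are equidistributed modulo $p$. By Lemma \ref{lem-reduced} and the inductive hypothesis, there is a code $M'$ adapted to $(\calu',\calw')$, with a rectangular word $\omega'$.

Let $V$ be as in Lemma \ref{lem-inner}. For $v\in V$, put $\varphi(v)=b$ if $v$ is marked, and $\varphi(v)=a$ otherwise. Define
$$
M=\{v_1\cdots v_m:\ v_1,\dots,v_m\in V,\ \ \varphi(v_1)\cdots\varphi(v_m)\in M'\}.
$$
This is a finite set, and $M\cap a^*=\{a^n\}$.

Fix a configuration $\xi$. List the cuts of its $V$-parse $\pi_r$ in increasing order as $t_r(g)$, $g\in\ZZ$. Let $\xi_r$ be the configuration whose letter on $[g,g+1]$ is the image under $\varphi$ of the word between $t_r(g)$ and $t_r(g+1)$. Since $V$ is a code, the $M$-parses of $\xi$ are in bijection with the pairs consisting of a residue $r\in\ZZ_p$ and an $M'$-parse of $\xi_r$.

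By Lemma \ref{lem-inner} (i), the number $t_r(g)-pg$ is constant modulo $R$. It takes a fixed value $c_r$ for all very negative $g$, and a fixed value $d_r$ for all large $g$. Thus
\begin{equation}\label{e-offsets}
c_r\equiv r\bmod p,\qquad c_r\equiv d_r\equiv t_r(0)\bmod R.
\end{equation}
An $M'$-parse of $\xi_r$ with classes $(g,g')$ corresponds to an $M$-parse of $\xi$ with classes
\begin{equation}\label{e-classes}
(pg+c_r,\ pg'+d_r).
\end{equation}
Let $U\in\calu$ and $W\in\calw$. We count the $M$-parses of $\xi$ with classes in $U\times W$.

\medskip\noindent
{\it Case 1: no $\pi_r$ has a marked word.} Then each $\xi_r$ consists of letters $a$ only. Its $M'$-parses are the residue classes modulo $n'$, and they have $g=g'$. By (\ref{e-invariance}), (\ref{e-offsets}) and (\ref{e-classes}), the count is
$$
\sum_r|(U_r+d_r-c_r)\cap W|=\sum_r|U_r\cap W|=1.
$$

\medskip\noindent
{\it Case 2: some $\pi_r$ has a marked word.} By Lemma \ref{lem-inner} (iii), the marked words of all $p$ parses end at the same points. Let $t$ be the first of these, and number the cuts so that $t_r(0)=t$ for every $r$. Each $\xi_r$ then has its first $b$ on $[-1,0]$, and the parses agree from $t$ on. Hence $\xi_r=\xi'$ and $d_r=d$ do not depend on $r$. Moreover, $c_0,\dots,c_{p-1}$ are admissible by (\ref{e-offsets}).

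The sets $U^{(c_r)}$ are disjoint, so our count equals the number of $M'$-parses of $\xi'$ with left class in $\bigcup_rU^{(c_r)}\in\calu'$ and right class in $W^{(d)}\in\calw'$. This number is 1.

\medskip

We have shown that $M$ is adapted. To find a rectangular word, fix a marked word $v$, and let $\omega$ be obtained from $\omega'$ by substituting $a^p$ for $a$ and $v$ for $b$. The configuration $\langle\omega\rangle$ has a $V$-parse whose image under $\varphi$ is a translate of $\langle\omega'\rangle$. Since $\omega'$ contains $b$, we are in Case 2, and $\xi'$ is a translate of $\langle\omega'\rangle$. The classes of the parses of $\xi'$ form a product $W_0'\times U_0'$. By (\ref{e-classes}), those of $\langle\omega\rangle$ form the product
$$
\Big(\bigcup_r(pW_0'+c_r)\Big)\times(pU_0'+d).
$$
This completes the proof. \qed


\section{Fiber shifting}\label{sec-shifting}

In this section, $(\calu,\calw)$ is a closed dual pair, $M$ is adapted to it, and $\ell$ is the maximal length of a word in $M$.

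\subsection{Codes as tilings}

Let $\Omega$ be the set of pairs $(\eta,W)$, where $W\in\calw$ and $\eta$ is a right-infinite word with finitely many letters $b$, placed on $[0,\infty)$. Finite words act injectively on $\Omega$ by
$$
w(\eta,W)=(w\eta,\ W+|w|).
$$
Thus $w\Omega$ consists of all pairs whose word begins with $w$.

Let $F\subset\Omega$ be the set of pairs $(\eta,W)$ such that $\eta$ has a factorization over $M$ whose cuts eventually lie in $W$ modulo $n$. This set is nonempty, since $(aaa\cdots,W)\in F$ if and only if $0\in W$. The factorization is unique when it exists. Indeed, it extends by copies of $a^n$ to a parse with left class 0, and $M$ is adapted.

\begin{definition}\label{def-tiles}
A finite set of words $D$ {\em tiles} a subset of $\Omega$ if that subset is the disjoint union of the sets $dF$, $d\in D$.
\end{definition}

By the uniqueness just noted, $M$ tiles $F$. So does the set $M^m$ of products of $m$ codewords, for every $m\geq1$.

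\begin{lemma}\label{lem-shift} {\bf (Fiber shifting for codes)}
Let $C\subset M\setminus\{a^n\}$. For each $c\in C$, let $D_c$ be a set that tiles $F$. Then
$$
M'=(M\setminus C)\cup\bigcup_{c\in C}cD_c
$$
is a disjoint union, and $M'$ is adapted to $(\calu,\calw)$.
\end{lemma}

\begin{proof}
The sets $wF$, for the words $w$ listed above, are nonempty and partition $F$. Hence these words are distinct, and $M'$ tiles $F$. Also, $M'\cap a^*=\{a^n\}$.

Let $(\eta,W)\in F$. Applying the tiling repeatedly, we get a factorization of $\eta$ over $M'$ whose tails all belong to $F$. The distant tails contain no $b$, so the cuts eventually lie in $W$.

Conversely, suppose that $\eta$ has a factorization over $M'$ whose cuts eventually lie in $W$. Its distant tails belong to $F$. Since $wF\subset F$ for $w\in M'$, so do all of its tails, including $(\eta,W)$ itself. The sets $wF$ are disjoint, so this is the factorization found above. We conclude that, for both $M$ and $M'$, the number of such factorizations is $\one_F(\eta,W)$.

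Now fix a configuration, a class $y\in\ZZ_n$, and an integer $s\equiv y\bmod n$ far to the left of all letters $b$. For either code, the parses with left class $y$ correspond to the factorizations of the word starting at $s$. Hence $M$ and $M'$ have equally many parses with left class $y$ and right class in $W$. Summing over $y\in U$ proves the lemma.
\end{proof}

\subsection{Inserting a prescribed factor}

We first show that each member of $\calu$ can be completed to a tiling of $\Omega$. We then find a copy of $\Omega$ inside $F$ where that tiling can be placed.

\begin{lemma}\label{lem-cluster}
Let $Q\subset\NN$ be a set whose elements are distinct modulo $n$ and reduce to some $U\in\calu$. Then $\Omega$ is tiled by a finite set $T$ containing $a^Q$.
\end{lemma}

\begin{proof}
Represent the elements of $U$ by integers in $[0,n)$, and let $L\geq\ell+n$ be a multiple of $n$. Let $(\eta,W)\in a^L\Omega$, and extend $\eta$ to the left by letters $a$. A parse of this configuration with left class $y\in[0,n)$ has a cut at $y$. Since $M$ is adapted, $(\eta,W)$ lies in exactly one of the sets $a^yF$, $y\in U$.

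For $y\in U$, let $j\in Q$ be congruent to $y$. The set $F$ is the disjoint union of $a^nF$ and the sets $cF$ with $c\in M\setminus\{a^n\}$. Iterating this, we see that $a^yF$ is tiled by the word $a^{L+j}$ together with the words
$$
a^{y+kn}c,\qquad c\in M\setminus\{a^n\},\quad y\leq y+kn<L+j.
$$
Each of the latter contains $b$, so its tile is either contained in $a^L\Omega$ or disjoint from it. The words that begin with $a^L$ therefore tile $a^L\Omega$. Removing the prefix $a^L$ from them gives $T$.
\end{proof}

\begin{lemma}\label{lem-reset}
Suppose that $\omega_0$ is rectangular for $M$. Then $z\Omega\subset F$ for some word $z=a^i\omega_0a^j$ with $i,j\geq1$.
\end{lemma}

\begin{proof}
Let $W_0\times U_0$ be the set of classes of the parses of $\langle\omega_0\rangle$. Since $M$ is adapted,
$$
|U\cap W_0|\cdot|U_0\cap W|=1\quad\hbox{for all }U\in\calu,\ W\in\calw.
$$
The pair is closed, so that $U_0\in\calu$. Choose $i\geq\ell$ with $-i\in W_0$ modulo $n$, and let $j=2\ell+n$ and $s=|\omega_0|+j$.

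Let $(\eta,W)\in\Omega$. Consider the configuration with $\eta$ on $[s,\infty)$ and letters $a$ to its left. It has a parse $\pi$ with right class in $W+s$ and with some left class $y\in U_0$. The configuration $\langle\omega_0\rangle$ has a parse $\pi_0$ with classes $(-i,y)$.

Both parses contain all integers in $[|\omega_0|+\ell,\,s-\ell]$ that are congruent to $y$ modulo $n$, and there is at least one such integer. Start at $-i$, follow $\pi_0$ up to a common cut, and then follow $\pi$. This gives a factorization of $z\eta$ which shows that $z(\eta,W)\in F$.
\end{proof}

\begin{proposition}\label{prop-insert}
Suppose that $\omega_0$ is rectangular for $M$. Let $C\subset M\setminus\{a^n\}$, and for each $c\in C$ let $Q_c$ be a set as in Lemma \ref{lem-cluster}. Then there are a word $z$ containing the letter $a$, and an adapted code $M'\supset M\setminus C$, such that:

(i) for all $c\in C$ and $j\in Q_c$, the word $czba^j$ belongs to $M'$ and not to $M\setminus C$;

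(ii) $\omega_0$ is rectangular for $M'$.
\end{proposition}

\begin{proof}
Take $z$ from Lemma \ref{lem-reset}, and let $m=|z|$. Every word of $M^m$ has length at least $|z|$, so its tile is either contained in $z\Omega$ or disjoint from it. Since $z\Omega\subset F$, the words of $M^m$ that begin with $z$ tile $z\Omega$.

Let $T_c\supset a^{Q_c}$ be a tiling of $\Omega$ given by Lemma \ref{lem-cluster}. Then $zaT_c\cup zbT_c$ is another tiling of $z\Omega$. We exchange one for the other, and obtain the tiling
$$
D_c=(M^m\setminus z\Sigma^*)\cup zaT_c\cup zbT_c
$$
of $F$. Lemma \ref{lem-shift} now yields an adapted code $M'$ satisfying (i).

Each word of $M'$ either belongs to $M^*$ or begins with $cz$ for some $c\in C$. Words of the second kind have more letters $b$ than $\omega_0$. Hence every $M'$-parse of $\langle\omega_0\rangle$ refines to an $M$-parse with the same classes. Conversely, given an $M$-parse, choose $U$ and $W$ containing its classes. The $M'$-parse with classes in $U\times W$ must refine to it, because $M$ is adapted. The two codes thus have the same pairs of classes on $\langle\omega_0\rangle$, which proves (ii).
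\end{proof}


\section{Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-families}}

We prove Theorem \ref{thm-families} first. The translates of the sets $Q\in\calq$ and the translates of the sets $-P$, $P\in\calp$, form dual families in $\ZZ_n$. Enlarge them to a closed pair $(\calu,\calw)$. By Proposition \ref{prop-rectangle}, there is an adapted code with a rectangular word $\omega_0$.

There are finitely many choices of $P$ and $(Q_i)_{i\in P}$, and we treat them one at a time. At each stage, we have an adapted code for which $\omega_0$ is rectangular. It contains all words inserted for the earlier choices, and each of those words involves both letters.

Let $c$ be the power of $b$ in the current code. Apply Proposition \ref{prop-insert} to the reversed code and the reversed pair, with $C=\{c\}$ and with the set $P$, which reduces to a member of $-\calw$. Reversing back, we get an adapted code that contains the words
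$$
c_i=a^ibz'c,\qquad i\in P,
$$
for some word $z'$ independent of $i$. The earlier words are still present, and none of them equals any $c_i$.

Now apply Proposition \ref{prop-insert} again, with $C=\{c_i:\ i\in P\}$ and $Q_{c_i}=Q_i$. The new code keeps the earlier words. It also contains $a^i\omega a^j$ for all $i\in P$ and $j\in Q_i$, where
$$
\omega=bz'czb.
$$
After the last choice has been treated, we have the required code. It is finite and maximal by Lemma \ref{lem-adapted}.

Theorem \ref{thm-main} is the case $\calp=\{P\}$, $\calq=\{Q\}$. Its last assertion holds because $C_M(\omega)$ has exactly $n$ elements. \qed

\begin{remark}\label{rem-necessary}
The hypothesis of Theorem \ref{thm-families} cannot be weakened. Suppose that $C_M(\omega)=P\times Q$ and $C_M(\omega')=P'\times Q'$. The sum $Q+P'$ is direct modulo $n$, since otherwise some word $a^i\omega a^g\omega'a^j$ would have two factorizations. The same is true of $Q'+P$. As $|P|\,|Q|=|P'|\,|Q'|=n$, both sums are factorizations.
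\end{remark}

\subsection{Proof of Corollary \ref{cor-criterion}}

Theorem \ref{thm-main} shows that (ii) implies (i). The converse is essentially known, and we deduce it from \cite[Section 3]{Cor}. It is shown there that, for a finite maximal code $M$, a single factorization of $\ZZ_n$ borders all sets $C_M(w)$. In our language, $M$ is adapted to some dual pair $(\calu,\calw)$.

Assume that $M$ contains $a^n$ and $a^P\omega a^Q$. Since $M$ is a code, the elements of $P$ are distinct modulo $n$, and so are those of $Q$. Choose $U\in\calu$ that meets $-P$, and $W\in\calw$ that meets $|\omega|+Q$. Define $P',Q'\subset\ZZ_n$ as follows.
\begin{itemize}
\item $i\in P'$ if $\langle\omega\rangle$ has a parse with left class $-i$ and right class in $W$.
\item $j\in Q'$ if $\langle\omega\rangle$ has a parse with left class in $U$ and right class $|\omega|+j$.
\end{itemize}
Then $P'$ and $Q'$ contain the residues of $P$ and $Q$, respectively.

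For large $g$, consider the parses of $\langle\omega a^g\omega\rangle$ with left class in $U$ and right class in $W+|\omega|+g$. Splitting them at a cut in the middle run of letters $a$, we see that they correspond bijectively to the pairs $(i,j)\in P'\times Q'$ with $i+j\equiv g\bmod n$. There is exactly one such parse for each $g$. Hence $P'\oplus Q'=\ZZ_n$, and it remains to choose representatives that include $P$ and $Q$. \qed

\subsection{Proof of Corollary \ref{cor-orders}}

If $n$ is not a product of two coprime composite numbers, then it is a product of at most three primes or has the form $p^kq$. In this case, Cordero's theorem applies.

Suppose now that $n=n_1n_2$, with $n_1,n_2$ coprime and $n_\nu=m_\nu d_\nu$, where $m_\nu,d_\nu\geq2$. Identify $\ZZ_n$ with $\ZZ_{n_1}\times\ZZ_{n_2}$, and let $H_\nu=m_\nu\ZZ_{n_\nu}$. The box
$$
P=\{0,\dots,m_1-1\}\times\{0,\dots,m_2-1\}
$$
has no nonzero period, and $H=H_1\times H_2$ is a complement of it. Let $Q'$ be obtained from $H$ by shifting $H_1\times\{0\}$ by $(1,0)$. Let $Q''$ be obtained from $H$ by shifting $\{0\}\times H_2$ by $(0,1)$. These are fiber shifts of the kind used by Szab\'o \cite{Sz}, and both sets are again complements of $P$.

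We claim that $Q'$ and $Q''$ have no common nonzero period. Let $(s,t)$ be a period of $Q'$ with $t\neq0$. It carries the shifted row to an unshifted one, and an unshifted row to the shifted one. Thus $s\equiv-1\equiv1\bmod m_1$, so that $m_1=2$. Then $d_2$ is odd, so $d_2\geq3$, and some unshifted row is carried to an unshifted row. This forces $s\equiv0\bmod m_1$, a contradiction. Hence the periods of $Q'$ lie in $\ZZ_{n_1}\times\{0\}$. By symmetry, those of $Q''$ lie in $\{0\}\times\ZZ_{n_2}$, and the claim follows.

Apply Theorem \ref{thm-families} with $Q_i=Q'$ for one $i\in P$, and with $Q_i=Q''$ for all others. We obtain $M$ and $\omega$ with $C_M(\omega)=\bigcup_{i\in P}\{i\}\times Q_i$. Suppose that this set has a Krasner border $(I,J)$. Projecting onto the two coordinates, we find that $\one_J*\one_P$ and $\one_I*f$ are constant, where
$$
f=\one_{Q'}+(|P|-1)\one_{Q''}.
$$

By the classification of Krasner pairs \cite{KR}, one of the polynomials $\sum_{i\in I}X^i$ and $\sum_{j\in J}X^j$ divides $X^m-1$ for some proper divisor $m$ of $n$. In the second case, the Fourier transform of $\one_P$ is supported on the $m$-th roots of unity. Then $P$ has period $m$, which is impossible. In the first case, $f$ has period $m$ for the same reason. Since $|P|\geq4$, each value of $f$ determines the corresponding values of $\one_{Q'}$ and $\one_{Q''}$. Thus $m$ is a period of both sets, contrary to the claim. \qed

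\begin{remark}
A code $M$ is called {\em factorizing} if there are finite sets of words $S_1,S_2$ such that every word has a unique decomposition in $S_1M^*S_2$. In that case, the exponents of the powers of $a$ in $S_1$ and $S_2$ form a Krasner border of every $C_M(\omega)$. The codes constructed above for Corollary \ref{cor-orders} are therefore not factorizing.
\end{remark}


\section{Open questions}\label{sec-questions}

\subsection{General bayonet codes}

Theorem \ref{thm-families} realizes the complete bayonet codes in which every nonempty row is a complement of the set of left exponents. The rest of Cordero's question remains open.

\begin{question}
Is every complete bayonet code of the form $C_M(\omega)$ for some finite maximal code $M$?
\end{question}

The difficulty is visible in Lemma \ref{lem-inner}. The outer code may act only after the $p$ inner parses have merged, and merging destroys the information that a general bayonet code may have to transmit. We do not know whether this is a real obstruction.

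\subsection{Short middle words}

Our induction replaces each letter $b$ by a marked word, so the length of $\omega$ grows with every prime factor of $n$. One may ask whether a single letter suffices if the exponents are large.

\begin{question}
Let $P\oplus Q=\ZZ_n$. Does $\{a^n\}\cup a^{P+kn}\,b\,a^{Q+kn}$ have a finite completion for all sufficiently large $k$?
\end{question}

The words with one letter $b$ and small exponents are the subject of the triangle conjecture (see \cite{DF}, \cite{Cor}). Our construction gives no information about them. Corollary \ref{cor-orders} does show that, for the remaining orders $n$, the conjecture cannot be proved by finding a Krasner border common to all the sets $C_M(\omega)$.


\end{document}
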